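\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\title{The smoothed complexity of Delaunay triangulations\\ and convex hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Delaunay triangulation of $n$ points in $\R^3$, or equivalently their Voronoi diagram, can have quadratic size, whereas its size is linear for uniformly distributed points. Smoothed analysis asks how much of the worst case survives when arbitrary points of the unit ball are perturbed by Gaussian noise with standard deviation $\sigma$.

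We answer this question for all $n$ and $\sigma$: up to absolute constants, the largest possible expected size is $\min(n^2,\,n+n^{4/5}\sigma^{-3/5})$. In every fixed dimension $d\geq3$, we show that the smoothed size is linear if and only if $\sigma=\Omega(n^{-1/d})$, and in every odd dimension we find the order of the smoothed number of edges. For convex hulls, we find the order of the smoothed number of vertices for all $d$, $n$ and $\sigma$, and we show that the smoothed number of faces is of order $(\sqrt{\ln n}/\sigma+\ln n)^{(d-1)/2}$ as soon as $\sigma\geq n^{-2/(d-1)+\eta}$ for a fixed $\eta>0$.
\end{abstract}

\section{Preliminaries}

\subsection{Introduction}

The number of faces of a Delaunay triangulation governs the cost of computing and storing it. For $n$ points in $\R^d$, this number can be of order $n^{\lceil d/2\rceil}$ \cite{Klee}. In $\R^3$, points on two skew lines already give quadratic size. Much work has gone into explaining why such behavior is rare. The expected size is linear for uniform points in a ball \cite{Dwyer}. It is linear or nearly linear for well distributed samples of polyhedral or generic surfaces in $\R^3$ \cite{AB,ABL}, and tight bounds are known for samples of polyhedra in any dimension \cite{AAD}. Erickson \cite{Erickson} proved the bound $O(\Delta^3)$ in $\R^3$, where $\Delta$ is the ratio of the largest to the smallest interpoint distance. All these results restrict the configuration of the points.

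Smoothed analysis, introduced by Spielman and Teng \cite{ST}, allows an arbitrary configuration in the unit ball and only assumes that it is observed with noise of size $\sigma$. In this model, convex hulls have received the most attention. For Gaussian noise, Damerow and Sohler \cite{DS} bounded the expected number of vertices by $(1+\sigma^{-d})$ times a power of $\ln n$. Devillers, Glisse, Goaoc and Thomasse \cite{DGGT} gave upper and lower bounds for uniform noise in any dimension and for Gaussian noise in the plane, and Calka and Yukich \cite{CY} obtained exact asymptotics for perturbed uniform points on a sphere. The best planar bound for Gaussian noise is $O(\sqrt{\ln n}+\sigma^{-1/2}(\ln n)^{1/4})$, due to Huiberts, Lee and Zhang \cite{HLZ}. It nearly matches the lower bound of \cite{DGGT}. To our knowledge, the smoothed complexity under Gaussian noise has not been determined in any dimension $d\geq 3$, either for convex hulls or for Delaunay triangulations.

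Our starting point is the work of Brunel, Klusowski and Yang \cite{BKY} on the estimation of a convex support from noisy data. Extending \cite{GT}, they show that the largest projection of a noisy sample on a direction is resolved at the scale $\sigma/\sqrt{\ln n}$. The reason is that, $L$ standard deviations away from its mean, a Gaussian density changes by a constant factor over a length $\sigma/L$. They then pass from single directions to the whole body by convexity and a net of the sphere. We use the same two steps for counting. First, the resolution $\sigma/L$ implies that, on average, a constant proportion of the groups of observations that can be cut off by a half-space or a ball can be cut off with a margin. Second, by convexity, groups with a margin give rise to separated points on a sphere, so there are few of them. A multiscale version of this argument, together with a slicing step for edges, shows that the smoothed size of the Delaunay triangulation in $\R^3$ is of order
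\[
\begin{cases}
n^2 & \text{if } \sigma\leq n^{-2},\\
n^{4/5}\sigma^{-3/5} & \text{if } n^{-2}\leq\sigma\leq n^{-1/3},\\
n & \text{if } \sigma\geq n^{-1/3}.
\end{cases}
\]
The same method locates the threshold for linear size, and gives sharp bounds for convex hulls, in every dimension.

Several ingredients have earlier sources. Noise is used to create margins in \cite{HLZ,BH}, where the edges of a polygon are then counted through its perimeter and its angles, and in \cite{BDG}, where the aim is the stability of Delaunay triangulations. The passage from a convex body to a surrounding sphere comes from polytope approximation \cite{Dudley,BI}, and the lifting to a paraboloid is classical \cite{ES}. Our lower bound tiles the ball with copies of the familiar example of points on skew flats (see \cite{AAD}), at the smallest scale that withstands the noise.

\subsection{Notation}

The dimension $d\geq2$ is fixed and $n\geq d+1$. We write $|\cdot|$ for the Euclidean norm and for cardinality, $B(c,r)$ for the open ball with center $c$ and radius $r$, and $\kappa_d$ for the volume of $B(0,1)$. The standard normal distribution function is $\Phi$. The relation $a\lesssim b$ means that $a\leq Cb$ for a constant $C$ depending only on $d$, and $a\asymp b$ means that $a\lesssim b\lesssim a$.

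A number is \emph{dyadic} if it is an integer power of $2$. An \emph{$\ell$-cube} is a set of the form $\ell(z+[0,1)^d)$ with $z\in\Z^d$.

Given points $Y_1,\ldots,Y_n$ in general position, a nonempty set $I\subseteq\{1,\ldots,n\}$ is a \emph{Delaunay face} if some closed ball has the points $Y_i$, $i\in I$, on its boundary and contains no other $Y_j$. These faces have at most $d+1$ elements. They triangulate the convex hull of the points and are in bijection with the faces of the Voronoi diagram.

\subsection{Model and outline}

Let $x_1,\ldots,x_n$ be deterministic points of norm at most $1$, let $\varepsilon_1,\ldots,\varepsilon_n$ be independent standard Gaussian vectors in $\R^d$, and let $\sigma>0$. The points $x_i+\sigma\varepsilon_i$ are almost surely in general position. We denote by $\mathcal D_k(n,\sigma)$ the supremum, over $x_1,\ldots,x_n$, of the expected number of their Delaunay faces with $k$ vertices. We define $\mathcal H_k(n,\sigma)$ in the same way for the proper faces of their convex hull. The corresponding quantities for the total number of faces are $\mathcal D(n,\sigma)$ and $\mathcal H(n,\sigma)$.

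Face counts do not change under dilations. From now on we therefore work with
\begin{equation}\label{model}
Y_i=x_i+\varepsilon_i,\qquad |x_i|\leq\rho:=1/\sigma,\qquad i=1,\ldots,n,
\end{equation}
and we call $L_i=1+|\varepsilon_i|$ the \emph{level} of the $i$-th observation.

Section \ref{sec:margin} establishes the margin property and applies it to convex hulls. Section \ref{sec:del} contains the upper and lower bounds for Delaunay triangulations, which are combined in our main result, Corollary \ref{cor:main}. Section \ref{sec:disc} describes what remains open. The proofs of the corollary and of the lemmas are in Section \ref{sec:app}.

\section{Separation of extreme points in contaminated samples}\label{sec:margin}

We say that an open set $C$ \emph{cuts off} $I\subseteq\{1,\ldots,n\}$ if $Y_i\in C$ for $i\in I$ and $Y_j\notin C$ for $j\notin I$. It does so \emph{with margin} $t$ if, in addition, $B(Y_i,t)\subseteq C$ for all $i\in I$. Every proper face of the convex hull is cut off by an open half-space, and every Delaunay face is cut off by an open ball.

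For $y=(y_i)_{i\in I}\in(\R^d)^I$, let $L(y)=1+\max_{i\in I}|y_i-x_i|$ and
\[
g(y)=\begin{cases}
1/L(y) & \text{in the case of half-spaces},\\
\min\big(\diam\{y_i:i\in I\},\,1/L(y)\big) & \text{in the case of balls}.
\end{cases}
\]
Write $Y_I=(Y_i)_{i\in I}$, so that $L(Y_I)=\max_{i\in I}L_i$. We call $I$ \emph{deep} for half-spaces (respectively, for balls) if it is cut off by an open half-space (respectively, an open ball) with margin $g(Y_I)/24$. The first theorem reduces the counting of faces to the counting of deep sets, whatever the $x_i$'s are.

\begin{theorem}\label{thm:margin}
Let $I$ have $k$ elements. Then
\[
\PP[I\text{ is cut off by an open half-space}]\leq(12^d\sqrt e)^k\,\PP[I\text{ is deep for half-spaces}].
\]
If $k\geq2$, the same inequality holds with balls in place of half-spaces.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:margin}]
We treat both cases together and condition on $(Y_j)_{j\notin I}$. Let $\Omega$ and $\Omega^*$ be the sets of values of $Y_I$ for which $I$ is cut off and deep, respectively. They are semialgebraic, hence measurable. Let $p$ be the density of $Y_I$ and let $\|y\|=\max_{i\in I}|y_i|$.

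Since $L\geq1$, the function $g$ is bounded by $1$ and is $2$-Lipschitz for $\|\cdot\|$. Suppose that $\|y-y'\|\leq g(y)/4$. Then, for each $i\in I$,
\[
|y_i'-x_i|^2\leq|y_i-x_i|^2+\frac{L(y)g(y)}2+\frac{g(y)^2}{16}\leq|y_i-x_i|^2+1.
\]
Consequently,
\begin{equation}\label{eq:slow}
\|y-y'\|\leq\frac{g(y)}4\quad\Longrightarrow\quad
\frac{g(y)}2\leq g(y')\leq\frac{3g(y)}2\quad\text{and}\quad p(y)\leq e^{k/2}p(y').
\end{equation}

Let $y\in\Omega$ with $g(y)>0$, which excludes only a null set, and let $C$ cut off $I$ when $Y_I=y$. The set $C$ is either a half-space or a ball of radius at least $g(y)/2$, so it is a union of open balls of radius $g(y)/8$. Choose $c_i$ such that $y_i\in B(c_i,g(y)/8)\subseteq C$. Every $y'$ in $\prod_{i\in I}B(c_i,g(y)/16)$ satisfies $\|y-y'\|\leq g(y)/4$. Moreover, when $Y_I=y'$, the same set $C$ cuts off $I$ with margin $g(y)/16\geq g(y')/24$, so $y'\in\Omega^*$. This shows that
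\[
1\leq\Big(\kappa_d\big(g(y)/16\big)^d\Big)^{-k}\int_{\Omega^*}\mathbf 1\{\|y-y'\|\leq g(y)/4\}\diff y'.
\]
We multiply by $p(y)$, integrate over $\Omega$ and exchange the integrals. By \eqref{eq:slow},
\[
\int_\Omega p(y)\diff y\leq e^{k/2}\int_{\Omega^*}p(y')\,
\frac{\int\mathbf 1\{\|y-y'\|\leq g(y')/2\}\diff y}{\big(\kappa_d(g(y')/24)^d\big)^{k}}\diff y'
=(12^d\sqrt e)^k\int_{\Omega^*}p(y')\diff y'.
\]
Taking the expectation over $(Y_j)_{j\notin I}$ gives the result.
\end{proof}

Deep sets are counted with the following deterministic lemma. We only use it with $m\leq d+1$.

\begin{lemma}\label{lem:pack}
Let $R,\gamma>0$. Let $P_1,\ldots,P_N\in\R^m$ have norm at most $R$ and let $U_1,\ldots,U_N\in\R^m$ have norm at most $1$. If $\langle U_i,P_i-P_j\rangle\geq\gamma$ for all $i\neq j$, then $N\lesssim1+(R/\gamma)^{(m-1)/2}$.
\end{lemma}

For convex hulls, these two tools are enough.

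\begin{theorem}\label{thm:hull}
Let $\beta=\sqrt{\ln\big(e+n\min(1,\sigma)^{(d-1)/2}\big)}$. For all $n\geq d+1$ and $\sigma>0$,
\begin{equation}\label{eq:hull}
\mathcal H(n,\sigma)\lesssim\Big(\frac{\sqrt{\ln n}}\sigma+\ln n\Big)^{\frac{d-1}2}
\qquad\text{and}\qquad
\mathcal H_1(n,\sigma)\asymp\min\Big(n,\Big(\frac\beta\sigma+\beta^2\Big)^{\frac{d-1}2}\Big).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Fix $k\leq d$ and $\lambda\geq1$, and consider the $k$-element sets $I$ that are deep for half-spaces and satisfy $L(Y_I)\leq\lambda$. Let $U_I$ be the inner unit normal of a half-space witnessing that $I$ is deep, and let $P_I=k^{-1}\sum_{i\in I}Y_i$. Then $|P_I|\leq\rho+\lambda$. For two such sets $I\neq J$, the sets $I\setminus J$ and $J\setminus I$ are nonempty and have the same size, so
\[
\langle U_I,P_I-P_J\rangle=\frac1k\Big(\sum_{i\in I\setminus J}\langle U_I,Y_i\rangle-\sum_{j\in J\setminus I}\langle U_I,Y_j\rangle\Big)\geq\frac1{24k\lambda}.
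\]
By Lemma \ref{lem:pack}, the number of these sets is
\begin{equation}\label{eq:hullcount}
\lesssim(\rho\lambda+\lambda^2)^{(d-1)/2}.
\end{equation}
This holds for every realization and every $\lambda$. Take $\lambda=\max_iL_i$, whose moment of any fixed order $s$ is $O((\ln n)^{s/2})$. Theorem \ref{thm:margin} then gives the bound on $\mathcal H$.

For vertices, take $\lambda=A\beta$, with $A$ a constant large enough that $\PP[L_1>A\beta]\leq e^{-\beta^2}$. The expected number of observations with level above $\lambda$ is at most $ne^{-\beta^2}\leq\max(1,\rho)^{(d-1)/2}$. Together with \eqref{eq:hullcount} and Theorem \ref{thm:margin}, this gives the upper bound on $\mathcal H_1$.

We turn to the lower bound. If $\rho<\beta$, the required bound is $\lesssim(\ln n)^{(d-1)/2}$, and it suffices to take all $x_i=0$: the convex hull of $n$ standard Gaussian points has on average $\asymp(\ln n)^{(d-1)/2}$ faces, and as many vertices up to constants \cite{Raynaud,AS,BV}.

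Suppose that $\rho\geq\beta$. Let $\delta=A/\sqrt{\rho\beta}$, for a new constant $A\geq1$. Take a maximal $\delta$-separated subset of the unit sphere and discard points if it has more than $n$. Call the remaining points $v_1,\ldots,v_M$. Put $m$ or $m+1$ of the $x_i$'s at each $\rho v_j$, where $m=\lfloor n/M\rfloor\geq1$. We have $M\lesssim(\rho\beta)^{(d-1)/2}$, hence $m\gtrsim(e^{\beta^2}-e)\beta^{-(d-1)/2}$ and $\ln(e+m)\gtrsim\beta^2$, with constants independent of $A$. Define $\tau\geq0$ by $1-\Phi(\tau)=1/(2m)$. Then $1+\tau\gtrsim\beta$. The Gaussian hazard rate is increasing and is $\gtrsim1+\tau$ at $\tau$, so for some $c>0$ independent of $A$,
\[
1-\Phi(\tau+h)\leq\frac{e^{-2c\beta h}}{2m},\qquad h\geq0.
\]
Consider the half-space $\{y:\langle v_j,y\rangle>\rho+\tau\}$. It contains an observation of the $j$-th cluster with probability at least $1-e^{-1/2}>1/3$. Independently, it contains an observation of another cluster with probability at most
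\[
\sum_{l\neq j}2m\Big(1-\Phi\Big(\tau+\frac\rho2|v_j-v_l|^2\Big)\Big)\leq\sum_{r\geq1}(2r+3)^de^{-cA^2r^2},
\]
which is at most $1/2$ when $A$ is large enough. Hence each cluster contains a vertex of the convex hull with probability at least $1/6$. Since $M\gtrsim\min(n,(\rho\beta)^{(d-1)/2})$, the proof is complete.
\end{proof}

\begin{remark}
If $\sigma\geq n^{-2/(d-1)+\eta}$ for a fixed $\eta>0$, then $\beta^2$ is of order $\ln n$ and the two expressions in \eqref{eq:hull} agree up to a constant depending on $d$ and $\eta$. Since $\mathcal H\geq\mathcal H_1$, the bound on $\mathcal H$ is then sharp. For $d\leq3$, Euler's formula gives $\mathcal H\asymp\mathcal H_1$, so $\mathcal H$ is determined for every $\sigma$. For $d=2$, this closes the gap left between \cite{DGGT} and \cite{HLZ}.
\end{remark}

\section{Application to Delaunay triangulations of noisy data}\label{sec:del}

Under the map $y\mapsto\hat y=(y,|y|^2)\in\R^{d+1}$, balls become half-spaces, so Lemma \ref{lem:pack} applies again. Delaunay faces occur at all scales, however, and we must count them cube by cube.

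\begin{theorem}\label{thm:upper}
Let $\theta=\frac{d-1}{3d+1}$. For all $n\geq d+1$ and $\sigma>0$,
\[
\mathcal D(n,\sigma)\lesssim n+n(n\sigma^d)^{-1/2}
\qquad\text{and}\qquad
\mathcal D_2(n,\sigma)\lesssim n+n(n\sigma^d)^{-\theta}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We use two deterministic lemmas. The first one is a local count, in which pairs gain one dimension.

\begin{lemma}\label{lem:local}
Let $2\leq k\leq d+1$, let $0<t\leq\ell$ and let $Q$ be an $\ell$-cube. Consider the $k$-element sets $I$ that are cut off by an open ball with margin $t$, and such that $\{Y_i:i\in I\}$ meets $Q$ and has diameter in $[\ell,2\ell)$. Their number is $\lesssim(\ell/t)^{d/2}$. If $k=2$, it is $\lesssim(\ell/t)^{(d-1)/2}$.
\end{lemma}

The second one is a standard fact, in the spirit of well-separated pair decompositions \cite{CK}. For dyadic $\ell$, call an $\ell$-cube \emph{active} if it contains a point $Y_i$ such that $\ell\leq|Y_i-Y_j|<2\ell$ for some $j$.

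\begin{lemma}\label{lem:active}
The total number of active cubes, over all dyadic $\ell$, is $\lesssim n$.
\end{lemma}

There are $n$ faces with one vertex. Fix $2\leq k\leq d+1$. By Theorem \ref{thm:margin}, it suffices to bound the expected number of $k$-element sets that are deep for balls. The \emph{type} of such a set $I$ is the pair $(\ell,\lambda)$ of dyadic numbers, with $\lambda\geq1$, such that
\[
\ell\leq\diam\{Y_i:i\in I\}<2\ell,\qquad\lambda\leq L(Y_I)<2\lambda.
\]

If $\ell\leq1/(2\lambda)$, then $I$ is cut off with margin $\ell/24$ and one of its points lies in an active $\ell$-cube. By Lemmas \ref{lem:local} and \ref{lem:active}, the number of deep sets of all these types together is $\lesssim n$.

Now let $\ell>1/(2\lambda)$ and let $N_{\ell,\lambda}$ be the number of deep sets of type $(\ell,\lambda)$. These sets are cut off with margin $1/(48\lambda)$. Their points lie in $B(0,\rho_\lambda)$, where $\rho_\lambda=2\lambda(1+\rho)$. We may thus assume that $\ell\leq2\rho_\lambda$, and the number of $\ell$-cubes meeting this ball is $\lesssim(\rho_\lambda/\ell)^d$. Let $n_\lambda$ be the number of observations with level at least $\lambda$. Assign each set to the $\ell$-cube that contains its point of highest level. At most $n_\lambda$ cubes are used, so Lemma \ref{lem:local} gives
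\begin{equation}\label{eq:all}
N_{\ell,\lambda}\lesssim\min\big(n_\lambda,(\rho_\lambda/\ell)^d\big)\,(\ell\lambda)^{d/2}.
\end{equation}

When $k=2$, we can do better. Let $m_Q$ be the number of observations in $Q$ with level at least $\lambda$, and let $m'_Q$ be the number of all observations within distance $2\ell$ of $Q$. The number of pairs assigned to $Q$ is
\[
\lesssim\min\big(m_Qm'_Q,(\ell\lambda)^{(d-1)/2}\big)\leq\sqrt{m_Qm'_Q}\,(\ell\lambda)^{(d-1)/4}.
\]
Since $\sum_Qm_Q=n_\lambda$ and $\sum_Qm'_Q\lesssim n$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:pairs}
N_{\ell,\lambda}\lesssim\min\Big(\sqrt{nn_\lambda}\,(\ell\lambda)^{(d-1)/4},\ (\rho_\lambda/\ell)^d(\ell\lambda)^{(d-1)/2}\Big)\qquad(k=2).
\end{equation}

To sum over $\ell$, we use that for fixed $p,q>0$ and all $A,B\geq0$,
\[
\sum_{\ell\text{ dyadic}}\min(A\ell^p,B\ell^{-q})\leq C_{p,q}\,A^{\frac q{p+q}}B^{\frac p{p+q}},
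\]
because the terms decay geometrically on both sides of the value of $\ell$ at which the two expressions are equal. We apply this to \eqref{eq:all} with $p=q=d/2$, and to \eqref{eq:pairs} with $p=(d-1)/4$ and $q=(d+1)/2$, for which $p/(p+q)=\theta<1/3$. We obtain
\[
\sum_{\ell>1/(2\lambda)}N_{\ell,\lambda}\lesssim
\begin{cases}
\lambda^d\,n_\lambda^{1/2}(1+\rho)^{d/2} & \text{for } 2\leq k\leq d+1,\\[2pt]
\lambda^d\,(nn_\lambda)^{(1-\theta)/2}(1+\rho)^{d\theta} & \text{for } k=2.
\end{cases}
\]
By Markov's inequality, $\E[n_\lambda]\lesssim n\lambda^{-6d}$. Both exponents of $n_\lambda$ lie in $[1/3,1]$. By Jensen's inequality, the expectations of the two bounds are therefore $\lesssim\lambda^{-d}n^{1/2}(1+\rho)^{d/2}$ and $\lesssim\lambda^{-d}n^{1-\theta}(1+\rho)^{d\theta}$. Summing over dyadic $\lambda\geq1$ and recalling that $\rho=1/\sigma$ ends the proof.
\end{proof}

\begin{remark}
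The proof counts all the $k$-element sets that are cut off by a ball. Hence the first bound also holds for the expected number of cells of the Voronoi diagram of order $k$, for $k\leq d+1$.
\end{remark}

The two terms of \eqref{eq:pairs} are equal when the ball is filled with cubes in each of which a constant proportion of the pairs are edges. The next theorem shows that this can happen.

\begin{theorem}\label{thm:lower}
Let $k\geq2$ and $a\geq1$ be integers with $k(a+1)\leq d+1$. For all $n\geq d+1$ and $\sigma>0$,
\[
\mathcal D_k(n,\sigma)\gtrsim n+\min\Big(n^k,\ n(n\sigma^d)^{-\frac{(k-1)a}{2d-a}}\Big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Every observation belongs to a Delaunay face with $k$ vertices, so $\mathcal D_k\geq n/k$. It remains to prove the second term. Below, $T\geq1$ and $A\geq T$ are large constants, chosen in this order, and $C_1,\ldots,C_4$ depend on $d$ but not on $T$ or $A$.

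Since $(k-1)+ka\leq d$, we can choose mutually orthogonal subspaces $E_0,E_1,\ldots,E_k$ of $\R^d$, with $\dim E_0=k-1$, together with linear isometries $\iota_s$ from $\R^a$ onto $E_s$ for $1\leq s\leq k$. Let $\pi$ be the orthogonal projection onto $E_0$, and let $v_1,\ldots,v_k$ be the vertices of a regular simplex inscribed in the unit sphere of $E_0$. For an integer $q\geq1$ with $kq^a\leq n$, set $h=Aq$ and $\ell=Aq^2$. A \emph{block} is a translate of the set of the $kq^a$ points
\[
x_{s,i}=\ell v_s+h\,\iota_s(i),\qquad 1\leq s\leq k,\quad i\in\{1,\ldots,q\}^a,
\]
which have norm at most $(1+\sqrt a)\ell$. We use $M=\lceil n/(kq^a)\rceil$ blocks, translated by distinct vectors $C_4\ell z$ with $z\in\Z^d$ and $|z|\lesssim M^{1/d}$. We remove points from the last block so that $n$ points remain. At least $M/2$ blocks are complete.

Fix a complete block, move the origin so that it corresponds to $z=0$, and fix indices $i_1,\ldots,i_k\in\{1,\ldots,q\}^a$. We claim that the observations $Y_{1,i_1},\ldots,Y_{k,i_k}$ form a Delaunay face with probability at least $1/2$. Let $\mathcal E$ be the event that $|\varepsilon_{s,i}|\leq T(1+|i-i_s|)$ for all the points of this block, and that for each $z\neq0$, all the noise vectors of the block at $C_4\ell z$ have norm at most $\ell|z|$. By Markov's inequality,
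\[
1-\PP[\mathcal E]\leq k\,\E|\varepsilon_1|^{2d}\Big(\sum_{i\in\Z^a}\big(T(1+|i|)\big)^{-2d}+q^a\sum_{z\in\Z^d\setminus\{0\}}(Aq^2|z|)^{-2d}\Big)\leq\frac12
\]
when $T$ is large enough. We now assume that $\mathcal E$ holds.

Let $w=h\sum_s\iota_s(i_s)$, let $\alpha$ be the affine function on $E_0$ with $\alpha(\ell v_s)=|x_{s,i_s}-w|^2$ for all $s$, and let $F(y)=|y-w|^2-\alpha(\pi y)$. By orthogonality,
\[
F(x_{s,i})=h^2|i-i_s|^2=A\ell\,|i-i_s|^2.
\]
We have $|w|\lesssim\ell$, $|\alpha(0)|\lesssim\ell^2$ and $|\nabla\alpha|\lesssim\ell$. If $A\geq(1+\sqrt a)T$, the noise vectors of the block have norm at most $\ell$. Since $|\nabla F|\lesssim\ell$ within distance $(2+\sqrt a)\ell$ of the origin,
\[
\big|F(Y_{s,i})-A\ell\,|i-i_s|^2\big|\leq C_1T\ell\,(1+|i-i_s|).
\]
Each point $\pi Y_{s,i_s}$ is within $2T$ of $\ell v_s$. If $A/T$ is large enough, these $k$ points span a simplex of $E_0$ whose heights are all $\gtrsim\ell$. The affine function $\alpha'$ on $E_0$ with $\alpha'(\pi Y_{s,i_s})=F(Y_{s,i_s})$ for all $s$ then satisfies $|\alpha'(0)|\lesssim T\ell$ and $|\nabla\alpha'|\lesssim T$. The function $G=F-\alpha'\circ\pi$ vanishes at the $k$ chosen observations, and for $i\neq i_s$,
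\[
G(Y_{s,i})\geq A\ell\,|i-i_s|^2-C_2T\ell\,|i-i_s|>0,
\]
provided that $A>C_2T$. Moreover, $G(y)=|y|^2+\langle b,y\rangle+b_0$ with $|b|\lesssim\ell$ and $|b_0|\lesssim\ell^2$. Hence $\{G\leq0\}$ is a closed ball contained in $B(0,C_3\ell)$. With $C_4=C_3+3+\sqrt d$, no observation of another block lies in it. This proves the claim.

The expected number of Delaunay faces with $k$ vertices is thus at least $Mq^{ka}/4\gtrsim nq^{(k-1)a}$. All the means have norm $\lesssim M^{1/d}\ell\lesssim(nq^{2d-a})^{1/d}$. They satisfy \eqref{model} if we take
\[
q=\Big\lfloor\min\Big((n/k)^{1/a},\ c\,(\rho^d/n)^{1/(2d-a)}\Big)\Big\rfloor
\]
for a small enough constant $c>0$. If $q\geq1$, this gives the stated bound. If $q=0$, then $\rho^d/n\lesssim1$ and the bound follows from $\mathcal D_k\geq n/k$.
\end{proof}

Theorems \ref{thm:upper} and \ref{thm:lower} combine into our main result.

\begin{corollary}\label{cor:main}
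\leavevmode
\begin{enumerate}
\item[(i)] If $d=3$, then for all $n\geq4$ and $\sigma>0$,
\[
\mathcal D(n,\sigma)\asymp\min\big(n^2,\ n+n^{4/5}\sigma^{-3/5}\big).
\]
\item[(ii)] If $d\geq3$ is odd, then for all $n\geq d+1$ and $\sigma>0$,
\[
\mathcal D_2(n,\sigma)\asymp\min\Big(n^2,\ n+n(n\sigma^d)^{-\frac{d-1}{3d+1}}\Big).
\]
\item[(iii)] For every $d\geq3$ and every positive sequence $(\sigma_n)$, we have $\mathcal D(n,\sigma_n)=O(n)$ if and only if $\liminf_n n^{1/d}\sigma_n>0$.
\end{enumerate}
\end{corollary}

\section{Discussion}\label{sec:disc}

\subsection{Remaining gaps in higher dimensions}

For $d\geq4$ and $\sigma\ll n^{-1/d}$, we have not determined the order of the total number of Delaunay faces. The exponent $1/2$ in Theorem \ref{thm:upper} is not optimal for $d=3$, and we do not expect it to be optimal in any fixed dimension. It is, however, the best exponent that is valid in all dimensions: with $k=a+1=\lfloor\sqrt{d+1}\rfloor$, the exponent $a^2/(2d-a)$ of Theorem \ref{thm:lower} tends to $1/2$ as $d\to\infty$. Similarly, for $d\geq4$, Theorem \ref{thm:hull} leaves open the order of the total number of faces of the convex hull when $\sigma\leq n^{-2/(d-1)+o(1)}$.

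\subsection{Non-Gaussian noise}

In the proof of Theorem \ref{thm:margin}, the distribution of the noise only enters through the comparison of densities in \eqref{eq:slow}. Apart from this, Section \ref{sec:del} only uses moments of $|\varepsilon_1|$. Theorems \ref{thm:upper} and \ref{thm:lower} and Corollary \ref{cor:main} therefore hold, with constants that also depend on $f$, for every positive $C^1$ noise density $f$ that has a finite moment of order $6d$ and satisfies $|\nabla\ln f(x)|=O(1+|x|)$. Independent logistic coordinates are an example. Uniform noise in a ball is not covered, since \eqref{eq:slow} fails near the boundary of its support.

\section{Appendix}\label{sec:app}

\subsection{Proof of Corollary \ref{cor:main}}

For (ii), the upper bound follows from Theorem \ref{thm:upper} and from $\mathcal D_2\leq n^2$. The lower bound is Theorem \ref{thm:lower} with $k=2$ and $a=(d-1)/2$, for which $a/(2d-a)=(d-1)/(3d+1)$.

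For (i), let $f_1,f_2,f_3$ be the numbers of edges, triangles and tetrahedra of the triangulation. Euler's formula gives $n-f_1+f_2-f_3=1$. Each triangle lies in at most two tetrahedra, so $f_2\geq2f_3$. It follows that $f_3\leq f_1$ and $f_2\leq2f_1$. Hence $\mathcal D\asymp n+\mathcal D_2$, and (i) is the case $d=3$ of (ii).

For (iii), the condition is sufficient by Theorem \ref{thm:upper}. If $n\sigma_n^d\to0$ along a subsequence, then Theorem \ref{thm:lower} with $k=2$ and $a=1$ shows that $\mathcal D(n,\sigma_n)/n\to\infty$ along that subsequence. \hfill$\square$

\subsection{Proofs of the intermediate lemmas}

\paragraph{Proof of Lemma \ref{lem:pack}:}
We may assume that $N\geq2$, so that no $U_i$ is zero. Choose $t_i>0$ such that $z_i=P_i+t_iU_i$ has norm $2R$. Then $t_i\geq R$. Using $|u+v|^2\geq4\langle u,v\rangle$, we get for $i\neq j$
\[
|z_i-z_j|^2\geq4\langle P_i-P_j,\ t_iU_i-t_jU_j\rangle\geq4(t_i+t_j)\gamma\geq8R\gamma.
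\]
The points $z_i/(2R)$ thus form a $\sqrt{2\gamma/R}$-separated subset of the unit sphere of $\R^m$, and such a set has $\lesssim1+(R/\gamma)^{(m-1)/2}$ elements. \hfill$\square$

\paragraph{Proof of Lemma \ref{lem:local}:}
The statement is deterministic, so after a similarity we may assume that $\ell=1$ and $Q=[0,1)^d$. The points of all the sets under consideration then have norm at most $R_0=\sqrt d+2$. To a ball with center $c$ and radius $r$ we associate the function
\[
f(y)=\frac{r^2-|y-c|^2}r=\big(r-|y-c|\big)\Big(1+\frac{|y-c|}r\Big).
\]
It equals $\langle U,\hat y\rangle$ plus a constant, where $U=(2c/r,-1/r)\in\R^{d+1}$. If the closed ball contains the points of one of our sets, then $r\geq1/2$ and $|c|\leq r+R_0$, so $|U|\lesssim1$.

For each set $I$, take a ball that cuts it off with margin $t$, and let $f_I$ and $U_I$ be as above. Then $f_I(Y_i)\geq t$ for $i\in I$ and $f_I(Y_j)\leq0$ for $j\notin I$. Let $P_I=k^{-1}\sum_{i\in I}\hat Y_i$, so that $|P_I|\lesssim1$. For $I\neq J$,
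\[
\langle U_I,P_I-P_J\rangle=\frac1k\Big(\sum_{i\in I\setminus J}f_I(Y_i)-\sum_{j\in J\setminus I}f_I(Y_j)\Big)\geq\frac tk.
\]
After dividing the $U_I$'s by a constant, Lemma \ref{lem:pack} with $m=d+1$ bounds the number of sets by a constant times $t^{-d/2}$.

Now let $k=2$, and let $B(c,r)$ cut off $I=\{i,i'\}$ with margin $t$. The closed ball with center $c$ and radius $r-t$ contains $Y_i$ and $Y_{i'}$. Shrink it about its center until one of these points is on its boundary, and then about that point until the other one is too. All the other observations are at distance at least $t$ from the resulting ball. We redefine $f_I$ and $U_I$ using this ball, so that
\begin{equation}\label{eq:tight}
f_I(Y_i)=f_I(Y_{i'})=0,\qquad f_I(Y_j)\leq-t\quad\text{for }j\notin I.
\end{equation}
Since $|Y_i-Y_{i'}|\geq1$, some coordinate varies by at least $1/\sqrt d$ along the segment $[Y_i,Y_{i'}]$. The closed middle third of this segment therefore meets a hyperplane on which one coordinate equals an integer multiple of $1/(3\sqrt d)$. The number of such hyperplanes within distance $R_0$ of the origin is $\lesssim1$, so it suffices to count the pairs whose middle third meets a given one, $H$.

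For each of these pairs, choose $\mu\in[1/3,2/3]$ with $\mu Y_i+(1-\mu)Y_{i'}\in H$, and let $P_I=\mu\hat Y_i+(1-\mu)\hat Y_{i'}$. A pair $J\neq I$ has an element outside $I$, which has weight at least $1/3$ in $P_J$. By \eqref{eq:tight},
\[
\langle U_I,P_I-P_J\rangle\geq t/3.
\]
All the points $P_I$ lie in the $d$-dimensional affine space $H\times\R$. Projecting the $P_I$'s and the $U_I$'s orthogonally onto the direction of this space preserves the last inequality and does not increase their norms. Lemma \ref{lem:pack} with $m=d$ then bounds the number of pairs by a constant times $t^{-(d-1)/2}$. \hfill$\square$

\paragraph{Proof of Lemma \ref{lem:active}:}
Let $S=\{Y_1,\ldots,Y_n\}$. For dyadic $\ell>\diam S$, let $S_\ell=\{Y_1\}$. For smaller dyadic $\ell$, obtain $S_\ell$ by extending $S_{2\ell}$ to a maximal subset of $S$ with pairwise distances at least $\ell$. These sets are nested, and every point of $S$ is at distance less than $\ell$ from $S_\ell$.

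Let $Q$ be an active $\ell$-cube, with $Y_i\in Q$ and $\ell\leq|Y_i-Y_j|<2\ell$. Choose points of $S_{\ell/4}$ within $\ell/4$ of $Y_i$ and of $Y_j$. They are distinct and less than $4\ell$ apart, so at least one of them is not in $S_{4\ell}$. We charge $Q$ to that point, which lies within $3\ell$ of $Q$. A given point belongs to $S_{\ell/4}\setminus S_{4\ell}$ for at most four dyadic values of $\ell$, and for each of them it is within $3\ell$ of a bounded number of $\ell$-cubes. Each of the $n$ points is therefore charged a bounded number of times. \hfill$\square$

\end{document}
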